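\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\en}{{\sf e}}
\renewcommand{\d}{{\rm d}}
\newcommand{\md}{{\rm md}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CAT}{{\sf CAT}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\BES}{{\sf BES}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Hess}{{\rm Hess}}
\newcommand{\Area}{{\rm Area}}
\newcommand{\cF}{\mathcal F}
\renewcommand{\div}{{\rm div}}

\begin{document}

\title{Eells-Sampson's inequality characterizes Alexandrov's non-positive curvature}
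\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the theorems of Eells-Sampson and Korevaar-Schoen. A complete length space is $\CAT(0)$ if and only if the Dirichlet problem for harmonic maps from compact Riemannian manifolds into it has solutions obeying the Bochner-Eells-Sampson inequality. The analogous statement holds for $\CAT(\kappa)$ with $\kappa<0$. No local compactness, convexity or infinitesimal Hilbertianity is assumed, and three-dimensional sources suffice.

The first step shows that the parallelogram identity for directional energies is already forced by the subharmonicity of the energy density on Euclidean domains. The second uses warped products to carry the inequality, which is an interior statement, up to the boundary.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $u:M\to N$ be a smooth harmonic map between Riemannian manifolds. Denote by $\pi_u$ the pull-back of the metric of $N$ and by $\en_u:={\rm tr}\,\pi_u=|\d u|^2_{\sf HS}$ the energy density. It was found by Eells-Sampson \cite{ES64} that if the sectional curvature of $N$ is at most $\kappa$, then
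\begin{equation}
\label{eq:BES}
\Delta\frac{\en_u}2\geq\la\Ric_M,\pi_u\ra-\kappa\big(\en_u^2-|\pi_u|^2\big).
\end{equation}
For $\kappa=0$ this is the origin of their Lipschitz estimate and of their rigidity theorem.

Starting with \cite{GS92} and \cite{KS93}, this theory has been carried over to singular spaces. Korevaar-Schoen solved the Dirichlet problem for $\CAT(0)$ targets. Inequality \eqref{eq:BES} was proved for $\CAT(\kappa)$ targets by Freidin \cite{Fre} and Freidin-Zhang \cite{FZ}. Gigli-Tyulenev \cite{GT1}, \cite{GT2} laid the foundations for $\RCD$ sources, proving in particular the parallelogram identity
\begin{equation}
\label{eq:par}
|\d u(Z_1+Z_2)|^2+|\d u(Z_1-Z_2)|^2=2\big(|\d u(Z_1)|^2+|\d u(Z_2)|^2\big)
\end{equation}
for the directional energies of maps into universally infinitesimally Hilbertian spaces. By \cite{DGPS}, these include the $\CAT(0)$ ones. Lipschitz regularity in that setting, with variants of \eqref{eq:BES} for the local Lipschitz constant, is due to Gigli \cite{Gig} and Mondino-Semola \cite{MS}; see \cite{Gen}, \cite{HZZ}, \cite{HW} for recent developments.

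In all these works the curvature bound on the target is an assumption. The program of \cite{GT1} rests on the view that $\RCD$ and $\CAT(0)$ are the right classes for the Eells-Sampson theory. For the source this view is backed by a theorem, since Bochner's inequality for real valued functions characterizes $\RCD$ spaces (\cite{AGS15}, \cite{EKS15}). We know of no such theorem for the target, although both the energy and inequality \eqref{eq:BES} make sense for maps into any complete metric space $\Y$. The aim of this paper is to provide one. Our main results are:
\begin{itemize}
\item[i)] Let $\kappa\leq0$. A complete length space $\Y$ is $\CAT(\kappa)$ \emph{if and only if}, for every compact Riemannian manifold $M$ with boundary, every Lipschitz map $\partial M\to\Y$ is the trace of an energy minimizer satisfying \eqref{eq:BES}. It is enough to consider three-dimensional $M$. See Theorem \ref{thm:main}.
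\item[ii)] Suppose only that this holds, with $\kappa=0$, on convex domains of $\R^3$, where \eqref{eq:BES} just says that $\en_u$ is subharmonic. Then every locally Lipschitz map from a Riemannian manifold to $\Y$ satisfies \eqref{eq:par}. See Theorem \ref{thm:par}.
\item[iii)] Suppose that $\Y$ has a conical bicombing, as Busemann spaces and Banach spaces do. Then subharmonicity of the energy density on Euclidean domains already characterizes the $\CAT(0)$ condition. See Theorem \ref{thm:bicombing}.
\end{itemize}
Some comments are in order. For a smooth Riemannian target the necessity of the curvature bound in $(i)$ is elementary, because one can choose a harmonic map whose Hessian vanishes at a given point. In a metric space there are no jets to prescribe. We rely instead on the isoperimetric characterization of upper curvature bounds of Lytchak-Wenger \cite{LW18} and Stadler-Wenger \cite{SW}. The link between subharmonicity and isoperimetry goes back to Beckenbach-Rad\'o \cite{BR33}. For discs in spaces already known to have curvature bounded above, it is used for instance in \cite{Mes} and \cite{LS}. Two obstacles appear when nothing is known about $\Y$.

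The first is that $\Y$ could be of Finsler type. This is excluded by $(ii)$, which says that \eqref{eq:par} is a necessary condition for the Eells-Sampson theory. The statement is similar in spirit to the non-contraction of the heat flow on non-Euclidean normed spaces proved by Ohta-Sturm \cite{OS12}, where the norm is on the source. In the proof we perturb an almost linear map on a thin slab. The first order term of $\Delta\en_u$ then involves the fourth Hermite coefficient of the squared metric differential, and we show that this coefficient must vanish.

The second obstacle is that \eqref{eq:BES} says nothing at the boundary. Consider the closed unit disc with the length metric in which arcs of the boundary circle count for half of their length. The identity is a harmonic map into this space and has constant energy density. Yet its area is $\pi$ and its boundary has length $\pi$, so the Euclidean isoperimetric inequality fails. To rule out such boundary layers we minimize an energy whose weight grows towards the boundary like a small negative power of the distance. The weight makes the normal derivative small, and with it the possible jump of the tangential energy. At the same time the error it produces in \eqref{eq:BES} is proportional to the exponent. Weighted harmonic discs are harmonic maps from warped solid tori, so \eqref{eq:BES} applies to them.

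\bigskip

Two questions are left open. We do not treat $\kappa>0$. Moreover, the weighted argument uses the Ricci tensor in \eqref{eq:BES}, not just its lowest eigenvalue, and we do not know whether the bicombing can be dispensed with in $(iii)$.

\section{Preliminaries}
\subsection{Sobolev maps and metric differentials}
Throughout, $(\Y,\sfd_\Y)$ is a complete metric space. A \emph{domain} is a compact connected smooth Riemannian manifold with non-empty smooth boundary. We write $D$ for the closed unit disc and $\gamma$ for the standard Gaussian measure on any Euclidean space. Differential inequalities are understood in the sense of distributions in the interior.

We use the Korevaar-Schoen space $W^{1,2}(M,\Y)$ on a domain $M$. For the following facts see \cite[Chapter 1]{KS93}, \cite[Sections 3, 4]{LW17} and \cite{GT2}.

A map $u\in W^{1,2}(M,\Y)$ has at a.e.\ $x$ an approximate metric differential $\md_xu$, which is a seminorm on $T_xM$. For a smooth vector field $Z$, the directional energy density $|\d u(Z)|$ equals $\md u(Z)$. The energy density and the energy are
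\[
\en_u(x)=\int_{T_xM}\md_xu(G)^2\,\d\gamma(G),\qquad E(u)=\int_M\en_u.
\]
They are normalized so that $\en_u=|\d u|^2_{\sf HS}$ in the smooth case. In dimension two $E$ is conformally invariant.

The chain rule holds under bi-Lipschitz changes of variable. If $\Lambda:\Y\to\R$ is 1-Lipschitz, then $\Lambda\circ u\in W^{1,2}(M)$ and $|\d(\Lambda\circ u)(\cdot)|\leq\md u(\cdot)$ a.e. Along almost every coordinate line, $u$ is absolutely continuous with speed given by $\md u$. The limits along the lines normal to $\partial M$ define the trace, and maps with the same trace on a hypersurface can be glued along it.

We call $u$ \emph{harmonic} if it minimizes $E$ among the Sobolev maps with the same trace. We call $u$ \emph{Hilbertian} if $\md_xu$ is induced by a (possibly degenerate) scalar product for a.e.\ $x$. Hilbertian maps satisfy \eqref{eq:par}.

\subsection{The pull-back tensor and the condition $\BES(\kappa)$}
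Given a seminorm $s$ on $\R^n$ and a symmetric matrix $C\geq0$, let $\cF_s(C)$ be the integral of $s^2$ against the centered Gaussian measure with covariance $C$. In other words,
\[
\cF_s(AA^T)=\int s(AG)^2\,\d\gamma(G)\qquad\text{for every matrix }A.
\]
We also define the symmetric bilinear form
\begin{equation}
\label{eq:pi}
\pi_s(a,b):=\frac12\int s(G)^2\big(\la G,a\ra\la G,b\ra-\la a,b\ra\big)\,\d\gamma(G),
\end{equation}
and we recall the Hermite polynomials $H_3(y)=y^3-3y$ and $H_4(y)=yH_3(y)-H_3'(y)$.
\begin{lemma}[Basic properties of $\cF_s$]\label{le:F}
The following hold.
\begin{itemize}
\item[i)] $\cF_s$ is continuous, 1-homogeneous and non-decreasing, and $\cF_s(aa^T)=s(a)^2$.
\item[ii)] $\cF_s$ is smooth on $\{C>0\}$. There, each of its derivatives is locally bounded by $\cF_s(I)$ times a constant independent of $s$. Its differential at $I$ is $\pi_s$, and for $|\xi|=1$
\begin{equation}
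\label{eq:second}
\frac{\d^2}{\d\tau^2}\Big|_{\tau=0}\cF_s(I+\tau\xi\xi^T)=\frac14\int s(G)^2H_4(\la\xi,G\ra)\,\d\gamma(G).
\end{equation}
\item[iii)] $\pi_s\geq0$ and ${\rm tr}\,\pi_s=\cF_s(I)$. If $s^2$ is a quadratic form, then $\pi_s(a,a)=s(a)^2$.
\end{itemize}
\end{lemma}
\begin{proof}
The Gaussian measure with covariance $C+C'$ is the convolution of those with covariances $C$ and $C'$. Hence monotonicity follows from the convexity of $s^2$ and Jensen's inequality. The rest of $(i)$ is clear. For $(ii)$, differentiate the Gaussian density with respect to the covariance. The first two claims in $(iii)$ follow from monotonicity and homogeneity. The last holds because $\cF_s$ is linear when $s^2$ is quadratic.
\end{proof}
For $u\in W^{1,2}(M,\Y)$ we put $\pi_u:=\pi_{\md u}$. Thus $\pi_u$ is the derivative of $\en_u$ with respect to the inverse of the metric of $M$, and for Hilbertian maps it is the pull-back tensor of \cite{KS93}. Lemma \ref{le:F} gives $|\pi_u|\leq\en_u$. With this definition the usual formula for inner variations (compare \cite{GS92}) holds for every target.
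\begin{lemma}[Inner variations]\label{le:inner}
Let $\Omega\subset\R^n$ be a domain and $u\in W^{1,2}(\Omega,\Y)$ harmonic. Then for every smooth vector field $Z$ with compact support in the interior of $\Omega$
\[
\int_\Omega2\la\pi_u,\nabla Z\ra-\en_u\,\div Z=0.
\]
\end{lemma}
\begin{proof}
Put $\Psi:={\rm id}+\eps Z$. Changing variables, we get
\[
E(u\circ\Psi)=\int_\Omega\frac{\cF_{\md_yu}(D\Psi\,D\Psi^T)}{\det D\Psi}\,\d y,
\]
where $D\Psi$ is evaluated at $\Psi^{-1}(y)$. By $(ii)$ of Lemma \ref{le:F} we can differentiate under the integral sign at $\eps=0$.
\end{proof}
\begin{definition}[The condition $\BES(\kappa)$]\label{def:bes}
Let $\kappa\leq0$ and let $M$ be a domain. We say that $\Y$ satisfies $\BES(\kappa)$ on $M$ if every Lipschitz map $\partial M\to\Y$ is the trace of at least one harmonic map $u\in W^{1,2}(M,\Y)$ for which \eqref{eq:BES} holds.
\end{definition}
The term $-\kappa(\en_u^2-|\pi_u|^2)$ is non-negative. Hence \eqref{eq:BES} can always be tested against non-negative functions, and $\BES(\kappa)$ implies $\BES(0)$. Also,
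\begin{equation}
\label{eq:lip}
\text{a Sobolev map satisfying \eqref{eq:BES} with $\kappa\leq0$ is locally Lipschitz in the interior.}
\end{equation}
Indeed, $\Delta\en_u\geq-C\en_u$ for some constant $C$, and such subsolutions are locally bounded from above. Moreover, $\md u(a)^2\leq\en_u|a|^2$ by $(i)$ of Lemma \ref{le:F}.

One implication of our main theorem is known:
\begin{theorem}[Korevaar-Schoen, Freidin]\label{thm:known}
Let $\Y$ be $\CAT(\kappa)$ with $\kappa\leq0$. Then every harmonic map from a domain to $\Y$ satisfies \eqref{eq:BES}, and $\Y$ satisfies $\BES(\kappa)$ on every domain.
\end{theorem}
\begin{proof}
The inequality is \cite[Theorem 1]{Fre}, up to scaling. A Lipschitz boundary datum has a Lipschitz extension, obtained by contracting it along geodesics to a point within a collar. Then \cite[Theorem 2.2]{KS93} provides the harmonic map.
\end{proof}

\subsection{The isoperimetric characterization of upper curvature bounds}
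For a Hilbertian map $u\in W^{1,2}(D,\Y)$ we put
\[
\Area(u):=\int_D\sqrt{\det\pi_u}\leq\frac12E(u).
\]
Let $\delta_\kappa(\ell)$ be the area of the round disc of perimeter $\ell$ in the model plane of curvature $\kappa\leq0$. In particular $\delta_0(\ell)=\frac{\ell^2}{4\pi}$.
\begin{theorem}[Stadler-Wenger]\label{thm:SW}
Let $\Y$ be a complete length space, $\kappa\leq0$ and $r_0>0$. Assume that for every constant speed loop $\phi:\partial D\to\Y$ of length $\ell<r_0$
\[
\inf\big\{\Area(u)\ :\ u\in W^{1,2}(D,\Y)\text{ is Hilbertian with trace }\phi\big\}\leq\delta_\kappa(\ell).
\]
Then every closed ball of radius at most $r_0/4$ in $\Y$ is convex and $\CAT(\kappa)$.
\end{theorem}
This is \cite[Theorem C]{SW} for a constant sequence of spaces; see also the remark following that statement. For proper spaces see \cite{LW18}. The hypothesis in \cite{SW} is a bound on the inscribed Riemannian area of Sobolev fillings of all Lipschitz loops, and it follows from ours for two reasons. First, on Hilbertian maps that area coincides with $\Area$. Second, a Lipschitz loop is joined to its constant speed reparametrization by a Lipschitz annulus of zero area, obtained by interpolating the two parameters linearly.

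\section{The parallelogram identity}
This section is devoted to the following result.
\begin{theorem}[Subharmonicity forces the parallelogram identity]\label{thm:par}
Let $\Y$ be a complete metric space satisfying $\BES(0)$ on every convex domain of $\R^3$. Then every locally Lipschitz map from a Riemannian manifold to $\Y$ is Hilbertian. In particular, if $\Y$ is a Banach space, then it is a Hilbert space.
\end{theorem}

\subsection{Harmonic maps on thin slabs}
Let $f$ be a Lipschitz map from an open subset of $\R^2$ to $\Y$. We say that $x_0$ is a \emph{good point} if, putting $s:=\md_{x_0}f$, we have
\begin{equation}
\label{eq:good}
\sfd_\Y(f(x),f(x'))=s(x-x')+o(|x-x_0|+|x'-x_0|)
\end{equation}
and $x_0$ is a Lebesgue point of $x\mapsto\md_xf$. Here seminorms are regarded as continuous functions on the unit circle. By Kirchheim's theorem \cite{Kir}, almost every point is good. The notion is invariant under affine changes of variable.
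\begin{proposition}\label{prop:hermite}
Let $\Y$ be as in Theorem \ref{thm:par}, let $x_0$ be a good point of $f$ and assume that $s=\md_{x_0}f$ is a norm. Then
\begin{equation}
\label{eq:hermite}
\int_{\R^2}s(p)^2H_4(\la\xi,p\ra)\,\d\gamma(p)=0\qquad\text{for every unit vector }\xi\in\R^2.
\end{equation}
\end{proposition}
\begin{proof}
We may assume $x_0=0$. Points of $\R^3=\R^2\times\R$ are written $(x,t)$ and vectors $G=(p,\zeta)$, so that $\partial_G=\partial_p+\zeta\partial_t$. Fix $v\in C^\infty_c(B_1,\R^2)$ and a non-negative $\alpha\in C^\infty_c(B_1)$. Fix also a non-negative $\beta\in C_c^\infty((0,1))$ with integral 1. Constants $C$ depend only on $s,v,\alpha,\beta$, and constants $C_h$ also on the parameter $h$ below.

\noindent{\bf The harmonic map.} For $h\in(0,1)$ choose a convex domain $\Omega$ with
\[
B_1\times[0,h]\subset\Omega\subset B_2\times[0,h].
\]
Let $\eps>0$ be so small that $\Psi:={\rm id}+\eps v$ is a diffeomorphism of $\R^2$. For small $r>0$ put $w(x,t):=f(r\Psi(x))$. Let $u$ be a harmonic map on $\Omega$ with the same trace as $w$ and with subharmonic energy density. For the rest of the proof, distances in $\Y$, metric differentials and energies are computed with respect to $\sfd_r:=\sfd_\Y/r$. This does not affect the properties of $u$.

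Since $0$ is a Lebesgue point of $\md f$, the energy $E(w)$ tends to $\int_\Omega\cF_s(D\Psi\,D\Psi^T)$ as $r\downarrow0$. Now $\cF_s$ is smooth near $I$ and $\int_\Omega Dv=0$. Hence for small $\eps$
\begin{equation}
\label{eq:upper}
E(u)\leq E(w)\leq\cF_s(I)|\Omega|+C\eps^2h+o(1)\qquad\text{as }r\downarrow0.
\end{equation}

\noindent{\bf First order expansion of $\md u$.} The norm $s$ is differentiable at a.e.\ $p\in\R^2$. Its differential $\ell_p$ satisfies $|\ell_p|\leq s$ and $\ell_p(p)=s(p)$, and it is positively 0-homogeneous in $p$. Define the 1-Lipschitz functions
\[
\Lambda_p(y):=\min_{x\in\bar B_2}\big(\ell_p(x)+\sfd_r(y,f(rx))\big),\qquad y\in\Y.
\]
By \eqref{eq:good} we have $|\Lambda_p(f(rx))-\ell_p(x)|\leq\eta_r$ on $\bar B_2$, where $\eta_r$ is independent of $p$ and tends to 0 as $r\downarrow0$. Put
\[
q_p(x,t):=\frac{\Lambda_p(u(x,t))-\ell_p(x)}\eps.
\]
Then $q_p\in W^{1,2}(\Omega)$, and its trace satisfies
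\begin{equation}
\label{eq:trace}
|q_p-\ell_p(v)|\leq\eta_r/\eps\qquad\text{on }\partial\Omega.
\end{equation}
The function $q_p(x,t)$ is jointly measurable in $(p,x,t)$, and we choose its weak derivatives to be so as well. Define $R=R(x,t,G)$ by
\begin{equation}
\label{eq:expansion}
\md u(G)^2=s(p)^2+2\eps\,s(p)\,\partial_Gq_p+R.
\end{equation}
Since $\md u(G)\geq|\partial_G(\Lambda_p\circ u)|=|s(p)+\eps\partial_Gq_p|$, we have
\begin{equation}
\label{eq:Rpos}
R\geq\eps^2(\partial_Gq_p)^2\geq0.
\end{equation}
Below, $\iint$ denotes integration in $(x,t)\in\Omega$ and in $G$ with respect to $\gamma$.

We have $\int_\Omega\partial_G(\ell_p(v))=0$. Thus \eqref{eq:trace} and the divergence theorem give $|\int_\Omega\partial_Gq_p|\leq C|G|\eta_r/\eps$. Integrating \eqref{eq:expansion} and using \eqref{eq:upper}, we see that $\iint R\leq C\eps^2h+o(1)$ as $r\downarrow0$. Since $R$ is positively 2-homogeneous in $G$, we can therefore fix $r=r(\eps,h)$ such that
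\begin{equation}
\label{eq:R}
\iint(1+|G|^2)R\leq C\eps^2h\qquad\text{and}\qquad\eta_r\leq\eps h.
\end{equation}
The function $q_p$ does not depend on $\zeta$, so the mean of $(\partial_Gq_p)^2$ with respect to $\zeta$ is at least $(\partial_tq_p)^2$. Hence \eqref{eq:Rpos} and \eqref{eq:R} yield $\iint(\partial_tq_p)^2\leq Ch$. Integrating along vertical segments and recalling \eqref{eq:trace}, we obtain
\begin{equation}
\label{eq:close}
\int_{\R^2}\int_{B_1\times(0,h)}|q_p-\ell_p(v)|^2\,\d x\,\d t\,\d\gamma(p)\leq Ch^3.
\end{equation}

\noindent{\bf Use of subharmonicity.} Let $\varphi(x,t):=h^{-1}\alpha(x)\beta(t/h)$. Lemma \ref{le:inner} with $Z=(\nabla_x\varphi,0)$, written out by means of \eqref{eq:pi}, and the subharmonicity of $\en_u$ give respectively
\[
\iint\md u(G)^2\,(\partial_G\partial_p\varphi-2\Delta_x\varphi)=0,\qquad\iint\md u(G)^2\,(\Delta_x\varphi+\partial_t^2\varphi)\geq0.
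\]
Subtracting the first relation from the second, we get
\[
\iint\md u(G)^2\,L_G\varphi\geq0,\qquad\text{where }L_G:=3\Delta_x+\partial_t^2-\partial_G\partial_p.
\]
We insert \eqref{eq:expansion} here. The term $s(p)^2$ contributes 0, and by \eqref{eq:R} the term $R$ contributes at most $C_h\eps^2$. In the remaining term we integrate by parts. The point of the combination $L_G$ is that the derivatives in $t$ cancel upon averaging in $\zeta$:
\[
\int_\R\partial_GL_G\,\d\gamma(\zeta)=3\Delta_x\partial_p+\partial_t^2\partial_p-(\partial_p^2+\partial_t^2)\partial_p=3\Delta_x\partial_p-\partial_p^3.
\]
Therefore
\[
\iint s(p)\,q_p\,(\partial_p^3-3\Delta_x\partial_p)\varphi\geq-C_h\eps.
\]
By \eqref{eq:close} and the Cauchy-Schwarz inequality, replacing $q_p$ with $\ell_p(v)$ changes the left hand side by at most $Ch^{-1}h^{3/2}h^{1/2}=Ch$. Thus
\[
\int_{B_1}\int_{\R^2}s(p)\,\ell_p(v(x))\,(\partial_p^3-3\Delta\partial_p)\alpha(x)\,\d\gamma(p)\,\d x\geq-Ch-C_h\eps.
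\]

\noindent{\bf Conclusion.} The left hand side depends neither on $\eps$ nor on $h$. Letting $\eps\downarrow0$ and then $h\downarrow0$, we see that it is non-negative. It is also linear in $v$, which is arbitrary. Hence for every $x\in B_1$ the covector
\[
\int_{\R^2}s(p)\,\big((\partial_p^3-3\Delta\partial_p)\alpha(x)\big)\,\ell_p\,\d\gamma(p)
\]
vanishes. Choose $\alpha$ equal to $1+\la\xi,x\ra^3/6$ near 0, take $x=0$ and apply the covector to $\xi$. Since $2s(p)\ell_p(\xi)=\partial_\xi(s^2)(p)$, we get
\[
\int_{\R^2}\partial_\xi(s^2)(p)\,H_3(\la\xi,p\ra)\,\d\gamma(p)=0.
\]
A Gaussian integration by parts turns this into \eqref{eq:hermite}.
\end{proof}

\subsection{From the fourth Hermite coefficient to the scalar product}
\begin{proof}[Proof of Theorem \ref{thm:par}]
Let $f$, $x_0$ and $s$ be as in Proposition \ref{prop:hermite}. For every invertible matrix $A$, the proposition also applies to $x\mapsto f(x_0+Ax)$, whose metric differential at 0 is $s\circ A$. Observe that
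\[
\cF_s\big(AA^T+\tau(A\xi)(A\xi)^T\big)=\cF_{s\circ A}(I+\tau\xi\xi^T).
\]
By \eqref{eq:second} and \eqref{eq:hermite}, the second derivative of $\cF_s$ at any $C>0$ in any direction $aa^T$ therefore vanishes. Hence $\tau\mapsto\cF_s(C+\tau aa^T)$ is affine on $[0,\infty)$. By $(i)$ of Lemma \ref{le:F}, its slope is $\lim_{\tau\to\infty}\cF_s(C/\tau+aa^T)=s(a)^2$. Taking $\tau=1$ and letting $C\to bb^T$, we obtain
\[
\cF_s(aa^T+bb^T)=s(a)^2+s(b)^2\qquad\forall a,b\in\R^2.
\]
Since $(a+b)(a+b)^T+(a-b)(a-b)^T=2aa^T+2bb^T$, the norm $s$ satisfies the parallelogram identity.

A degenerate seminorm on $\R^2$ is the modulus of a linear function, so it satisfies the identity as well. Thus Lipschitz maps defined on open subsets of $\R^2$ are Hilbertian.

Now let $u$ be a locally Lipschitz map on a manifold, and work in a chart. Given independent vectors $a,b$ with rational coordinates, apply the above on the planes parallel to them. By Fubini's theorem, $\md_xu$ satisfies the parallelogram identity on the pair $(a,b)$ for a.e.\ $x$. By continuity it then does so on all pairs. The last claim follows by considering linear maps.
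\end{proof}

\section{The curvature bound}
\subsection{Weighted harmonic discs}
For a smooth positive function $\psi$ on $D$ we consider the conformally invariant energy
\[
E_\psi(u):=\int_D\psi\,\en_u.
\]
\begin{lemma}[From solid tori to weighted discs]\label{le:torus}
Let $\kappa\leq0$ and let $\Y$ satisfy $\BES(\kappa)$ on every three-dimensional domain. Let $g_0$ be a smooth conformal metric on $D$, with Gauss curvature $K$, and let $\psi$ be as above. Then every Lipschitz loop $\phi$ is the trace of a locally Lipschitz, Hilbertian map $u$ which minimizes $E_\psi$ among the maps with this trace and satisfies
\begin{equation}
\label{eq:wBES}
\tfrac12\div(\psi\nabla\en_u)\geq\psi K\en_u-\la\Hess\,\psi,\pi_u\ra-2\kappa\psi\det\pi_u,
\end{equation}
all the quantities being computed with respect to $g_0$.
\end{lemma}
\begin{proof}
Let $M:=D\times(\R/\mathbb Z)$ with the metric $g_0+\psi^2\d z^2$. Let $U$ be the harmonic map given by Definition \ref{def:bes} for the boundary datum $(\theta,z)\mapsto\phi(\theta)$. By \eqref{eq:lip} and Theorem \ref{thm:par}, $U$ is locally Lipschitz and Hilbertian. Hence
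\[
E(U)=\int_0^1E_\psi(U(\cdot,z))\,\d z+\int_M\psi^{-2}|\d U(\partial_z)|^2,
\]
and almost every slice $U(\cdot,z)$ is a Sobolev map with trace $\phi$.

On the other hand, any $w\in W^{1,2}(D,\Y)$ with trace $\phi$ gives the competitor $(x,z)\mapsto w(x)$, whose energy is $E_\psi(w)$. It follows that $|\d U(\partial_z)|=0$ a.e. So $U(x,z)=u(x)$, where $u$ minimizes $E_\psi$.

On functions of $x$, the Laplacian of $M$ is $\psi^{-1}\div(\psi\nabla\,\cdot)$. On vectors tangent to $D$, the Ricci tensor of $M$ is $Kg_0-\psi^{-1}\Hess\,\psi$. Finally, $\en_u^2-|\pi_u|^2=2\det\pi_u$. Thus \eqref{eq:BES} becomes \eqref{eq:wBES}.
\end{proof}
We parametrize $D\setminus\{0\}$ by $(t,\theta)\mapsto e^{-t+i\theta}$, so that $\partial D=\{t=0\}$. For a Hilbertian map $u$ with Lipschitz trace $\phi$, whose metric speed we denote by $|\dot\phi|$, we put
\[
T(t):=\int_0^{2\pi}|\d u(\partial_\theta)|^2\,\d\theta,\qquad N(t):=\int_0^{2\pi}|\d u(\partial_t)|^2\,\d\theta,\qquad T_0:=\int_0^{2\pi}|\dot\phi|^2\,\d\theta.
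\]
We shall use radial weights of the form
\begin{equation}
\label{eq:weight}
\psi(t):=\exp\int_t^\infty b(s)\,\d s,\qquad b\in C^\infty_c((0,\delta)),\quad b\geq0,
\end{equation}
where $\delta>0$. Such a weight is constant near $t=0$ and equals 1 for $t\geq\delta$. By conformal invariance, $E_\psi(u)=\int_0^\infty\psi\,(T+N)\,\d t$.
\begin{lemma}[Radial variations]\label{le:radial}
Let $\psi$ be as in \eqref{eq:weight} and let $u$ be a Hilbertian minimizer of $E_\psi$ with Lipschitz trace $\phi$. Then $c:=T-N$ has an absolutely continuous representative, and
\begin{equation}
\label{eq:c}
c'=-2bN,\qquad c=0\ \text{ on }[\delta,\infty),\qquad0\leq c\leq T_0,\qquad\int_0^\infty|c'|\,\d t\leq T_0.
\end{equation}
\end{lemma}
\begin{proof}
Compare $u$ with $u(t+\eps\xi(t),\theta)$, where $\xi\in C^\infty_c((0,\infty))$. Changing variables and differentiating at $\eps=0$, we get
\[
\int_0^\infty\psi\,\xi'(N-T)-\psi'\xi\,(N+T)\,\d t=0.
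\]
This says that $(\psi c)'=\psi'(N+T)$, i.e.\ $c'=-2bN$. Hence $c$ is non-increasing. It is constant on $[\delta,\infty)$ and integrable, so it vanishes there. Also, $c$ equals a constant $c_0$ on an interval $(0,t_0)$ on which $b=0$.

It remains to prove that $c_0\leq T_0$. For small $\eps>0$ put $\lambda:=1-\eps/t_0$. Consider the map equal to $\phi(\theta)$ for $t\leq\eps$, to $u((t-\eps)/\lambda,\theta)$ for $\eps<t<t_0$, and to $u$ for $t\geq t_0$. It has trace $\phi$, and $\psi$ is constant on $(0,t_0)$. Thus minimality gives
\[
\int_0^{t_0}(N+T)\,\d t\leq\eps T_0+\int_0^{t_0}(\lambda^{-1}N+\lambda T)\,\d t.
\]
Differentiating at $\eps=0$, we obtain $0\leq T_0-c_0$.
\end{proof}
The next lemma contains the key cancellation: the term with $\psi''$, which would be too large for our purposes, drops out.
\begin{lemma}[Almost monotonicity]\label{le:mono}
In the setting of Lemma \ref{le:radial}, assume also that $u$ satisfies \eqref{eq:wBES} with $\kappa=0$ and $g_0$ the Euclidean metric. Then $\Phi(t):=e^{2t}T(t)$ has a locally Lipschitz representative on $(0,\infty)$, and
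\begin{equation}
\label{eq:mono}
\Phi(t)\leq\Phi(t_1)+e^{2\delta}\,T_0\Big(\delta+\sup_{s>0}s\,b(s)\Big)\qquad\forall t\geq t_1>0.
\end{equation}
\end{lemma}
\begin{proof}
The Euclidean metric is $e^{-2t}(\d t^2+\d\theta^2)$. Hence $\Hess\,\psi$ is diagonal in these coordinates, with
\[
\Hess\,\psi(\partial_t,\partial_t)=\psi''+\psi',\qquad\Hess\,\psi(\partial_\theta,\partial_\theta)=-\psi'.
\]
Integrating \eqref{eq:wBES} in $\theta$, we obtain in the sense of distributions on $(0,\infty)$
\begin{equation}
\label{eq:ode}
\tfrac12\Big(\psi\,\big(e^{2t}(T+N)\big)'\Big)'\geq-e^{2t}(\psi''N-\psi'c).
\end{equation}
Put $P:=\Phi'-e^{2t}c$. From $T+N=2T-c$ and $\psi c'=2\psi'N$, and from $e^{2t}N=\Phi-e^{2t}c$, we get respectively
\[
\tfrac12\psi\,\big(e^{2t}(T+N)\big)'=\psi P-\psi'e^{2t}N,\qquad(e^{2t}N)'=P-e^{2t}(c+c').
\]
So the left hand side of \eqref{eq:ode} equals $\psi P'+\psi'e^{2t}(c+c')-\psi''e^{2t}N$, and \eqref{eq:ode} reduces to
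\begin{equation}
\label{eq:P}
P'\geq e^{2t}\,b\,c'.
\end{equation}
In particular, $P$ has locally bounded variation and $\Phi$ is locally Lipschitz.

On the disc of radius $e^{-\delta}$ the function $\en_u$ is subharmonic. Since $c=0$ there, its mean over the circle of radius $e^{-t}$ is $\Phi(t)/\pi$. Hence $P=\Phi'\leq0$ a.e.\ on $(\delta,\infty)$. Integrating \eqref{eq:P} backwards, we find that for a.e.\ $t\in(0,\delta)$
\[
\Phi'(t)=e^{2t}c(t)+P(t)\leq e^{2\delta}\Big(T_0+\int_t^\delta b(s)|c'(s)|\,\d s\Big).
\]
The integral of the right hand side over $(0,\delta)$ is $e^{2\delta}\big(\delta T_0+\int_0^\delta s\,b(s)|c'(s)|\,\d s\big)$. The claim now follows from \eqref{eq:c}.
\end{proof}

\subsection{The sharp filling inequality}
\begin{proposition}\label{prop:fill}
Let $\Y$ satisfy $\BES(0)$ on every three-dimensional domain, and let $\phi$ be a Lipschitz loop in $\Y$. Then
\[
\inf\big\{E(u)\ :\ u\in W^{1,2}(D,\Y)\text{ is Hilbertian with trace }\phi\big\}\leq\int_0^{2\pi}|\dot\phi|^2\,\d\theta.
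\]
\end{proposition}
\begin{proof}
By Lemma \ref{le:torus} with $\psi\equiv1$, there is some $w\in W^{1,2}(D,\Y)$ with trace $\phi$. Fix $\delta\in(0,\frac12)$. Since $1/t$ is not integrable at 0, we can choose $b\in C^\infty_c((0,\delta))$ with
\[
0\leq b(t)\leq\frac\delta t,\qquad\int_0^\delta b\,\d t=\frac2\delta.
\]
Let $\psi$ be given by \eqref{eq:weight}, and let $u$ be given by Lemma \ref{le:torus} for the Euclidean metric. By Lemmas \ref{le:radial} and \ref{le:mono}, we may take $T$ and $N$ to be continuous.

Pick $t_*\in(0,\delta)$ with $\int_0^{t_*}b=1/\delta$, so that $\psi\geq e^{1/\delta}$ on $(0,t_*)$. By \eqref{eq:c} we have $\int_0^{t_*}2bN\leq T_0$. Hence there is $t_1\in(0,t_*)$ with $N(t_1)\leq\delta T_0$, and therefore
\[
T(t_1)=c(t_1)+N(t_1)\leq(1+\delta)T_0.
\]

\noindent{\bf Away from the boundary.} By \eqref{eq:mono} we have $e^{2t}T(t)\leq e^{2\delta}(1+3\delta)T_0$ for $t\geq t_1$. Since $N\leq T$, it follows that
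\[
\int_{t_1}^\infty(T+N)\,\d t\leq e^{2\delta}(1+3\delta)\,T_0.
\]

\noindent{\bf Near the boundary.} On $(0,\delta)$ we have $\psi(t)\leq(\delta/t)^\delta$, whence $\int_0^\delta\psi\leq2\delta$. Compare $u$ with the map equal to $\phi(\theta)$ for $t\leq\delta$ and to $w(t-\delta,\theta)$ for $t>\delta$. This gives $E_\psi(u)\leq2\delta T_0+E(w)$. Therefore
\[
\int_0^{t_1}(T+N)\,\d t\leq e^{-1/\delta}E_\psi(u)\leq e^{-1/\delta}\big(2\delta T_0+E(w)\big).
\]
The map $w$ does not depend on $\delta$, so the claim follows by adding the two estimates and letting $\delta\downarrow0$.
\end{proof}

\subsection{The case of $\Y$ with a conical bicombing}
Following \cite{DL15}, a \emph{conical bicombing} on $\Y$ is a choice, for all $y,y'\in\Y$, of a constant speed geodesic $\sigma_{yy'}:[0,1]\to\Y$ from $y$ to $y'$, such that
\[
\sfd_\Y(\sigma_{yy'}(t),\sigma_{zz'}(t))\leq(1-t)\,\sfd_\Y(y,z)+t\,\sfd_\Y(y',z')\qquad\forall y,y',z,z'\in\Y,\ t\in[0,1].
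\]
Busemann spaces, in particular $\CAT(0)$ spaces, and Banach spaces have one. In its presence no weight is needed.
\begin{lemma}\label{le:conical}
Assume that $\Y$ has a conical bicombing and that locally Lipschitz maps into $\Y$ are Hilbertian. Let $u\in W^{1,2}(D,\Y)$ be harmonic, with Lipschitz trace $\phi$ and with subharmonic Euclidean energy density. Then $N(t)=T(t)\leq e^{-2t}T_0$ for a.e.\ $t>0$.
\end{lemma}
\begin{proof}
By \eqref{eq:lip}, $u$ is locally Lipschitz, hence Hilbertian. Lemma \ref{le:radial} with $b=0$ gives $N=T$. By subharmonicity $e^{2t}T(t)$ is non-increasing, and hence so is $T$.

For a.e.\ $\tau>0$, the loop $u(\tau,\cdot)$ has metric speed $|\d u(\partial_\theta)|(\tau,\cdot)$. For such $\tau$ define
\[
w(t,\theta):=\sigma_{\phi(\theta)\,u(\tau,\theta)}(t/\tau),\qquad0\leq t\leq\tau.
\]
This map is Lipschitz, hence Hilbertian. Its derivatives satisfy
\[
|\d w(\partial_t)|^2\leq\frac1\tau\int_0^\tau|\d u(\partial_t)|^2(s,\theta)\,\d s,\qquad|\d w(\partial_\theta)|^2\leq\Big(1-\frac t\tau\Big)|\dot\phi|^2+\frac t\tau|\d u(\partial_\theta)|^2(\tau,\theta).
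\]
Since $w$ is a competitor for $u$ on $\{t<\tau\}$, we get
\[
\int_0^\tau(N+T)\,\d t\leq\int_0^\tau N\,\d t+\frac\tau2\big(T_0+T(\tau)\big).
\]
As $\int_0^\tau T\geq\tau T(\tau)$, this gives $T(\tau)\leq T_0$. Hence $e^{2t}T(t)\leq e^{2\tau}T_0$ for $t>\tau$, and we let $\tau\downarrow0$.
\end{proof}
\begin{theorem}[Euclidean sources suffice under convexity]\label{thm:bicombing}
A complete metric space with a conical bicombing is $\CAT(0)$ if and only if it satisfies $\BES(0)$ on every convex domain of $\R^2$ and of $\R^3$.
\end{theorem}
\begin{proof}
Necessity is part of Theorem \ref{thm:known}. For the converse, let $\phi$ be a constant speed loop of length $\ell$, so that $T_0=\frac{\ell^2}{2\pi}$. By Theorem \ref{thm:par} and Lemma \ref{le:conical}, $\phi$ is the trace of a Hilbertian map $u$ with $E(u)\leq T_0$. Thus $\Area(u)\leq\frac{\ell^2}{4\pi}$. Theorem \ref{thm:SW} then applies for every $r_0$, so $\Y$ is $\CAT(0)$.
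\end{proof}

\subsection{The general case}
We can now prove our main result.
\begin{theorem}[Converse of the Eells-Sampson theorem]\label{thm:main}
Let $\Y$ be a complete length space and $\kappa\leq0$. Then the following are equivalent:
\begin{itemize}
\item[i)] $\Y$ is $\CAT(\kappa)$.
\item[ii)] $\Y$ satisfies $\BES(\kappa)$ on every domain.
\item[iii)] $\Y$ satisfies $\BES(\kappa)$ on every three-dimensional domain.
\end{itemize}
\end{theorem}
\begin{proof}
The implication $(i)\Rightarrow(ii)$ is Theorem \ref{thm:known}, and $(ii)\Rightarrow(iii)$ is trivial.

\noindent{$\mathbf{(iii)\Rightarrow(i)}$ {\bf for} $\kappa=0$.} Let $\phi$ be a constant speed loop of length $\ell$. By Proposition \ref{prop:fill}, the infimum of the areas of its Hilbertian fillings is at most $\frac12T_0=\frac{\ell^2}{4\pi}$. Theorem \ref{thm:SW} applies for every $r_0$, so $\Y$ is $\CAT(0)$.

\noindent{$\mathbf{(iii)\Rightarrow(i)}$ {\bf for} $\kappa<0$.} By scaling we may take $\kappa=-1$. Since $\BES(-1)$ implies $\BES(0)$, we already know that $\Y$ is $\CAT(0)$.

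Let $\phi$ be a constant speed loop of length $\ell=2\pi\sinh R$, where $R>0$ and $\cosh R\leq2$. Identify $D$ conformally with the hyperbolic disc $B_R$, so that the metric reads
\[
\d\rho^2+\sinh^2\!\rho\,\d\theta^2=\sinh^2\!\rho\,(\d t^2+\d\theta^2).
\]
Let $u$ be given by Lemma \ref{le:torus} for this metric and $\psi\equiv1$. Put $J:=\sqrt{\det\pi_u}$, so that $J\leq\en_u/2$. Then
\begin{equation}
\label{eq:hyp}
\tfrac12\Delta\en_u\geq-\en_u+2J^2\geq-\en_u+4J-2.
\end{equation}
The map $u$ is also harmonic for the Euclidean metric, and its Euclidean energy density is subharmonic by Theorem \ref{thm:known}. So Lemma \ref{le:conical} applies, with $T_0=2\pi\sinh^2R$, and $T$ is continuous by Lemma \ref{le:mono}. Hence the mean $\bar\en(\rho)$ of the hyperbolic energy density over $\partial B_\rho$ is continuous in $\rho\in(0,R)$, and
\begin{equation}
\label{eq:mean}
\bar\en(\rho)=\frac{T+N}{2\pi\sinh^2\rho}\leq\frac{2\sinh^2R}{\sinh^2\rho}.
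\end{equation}
For $R'<R$ define on $B_{R'}$ the function
\[
\chi:=\frac12\Big(1-\frac{\cosh\rho}{\cosh R'}\Big).
\]
It satisfies $0\leq\chi\leq\frac14$ and $\Delta\chi=2\chi-1$, and it vanishes on $\partial B_{R'}$. Extend it by 0. The Laplacian of the extension is $2\chi-1$ in $B_{R'}$, plus a uniform measure on $\partial B_{R'}$ of total mass $\int_{B_{R'}}(1-2\chi)$. We test \eqref{eq:hyp} with this function; this is justified by smoothing it in $\rho$, because $\bar\en$ is continuous. After rearranging, we get
\[
\int_{B_{R'}}4\chi J+(1-4\chi)\frac{\en_u}2\leq\int_{B_{R'}}2\chi+\frac{\bar\en(R')}2\int_{B_{R'}}(1-2\chi).
\]
The left hand side is at least $\int_{B_{R'}}J$. Letting $R'\uparrow R$ and using \eqref{eq:mean}, we conclude that
\[
\Area(u)\leq|B_R|=\delta_{-1}(\ell).
\]
By Theorem \ref{thm:SW}, $\Y$ is locally $\CAT(-1)$. Being $\CAT(0)$, it is also simply connected. Hence it is $\CAT(-1)$ by the Cartan-Hadamard theorem \cite[Theorem II.4.1]{BH99}.
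\end{proof}
In a proper space the existence of minimizers is automatic, and the statement becomes simpler:
\begin{corollary}
Let $\kappa\leq0$ and let $\Y$ be a proper length space in which every Lipschitz loop is the trace of a map in $W^{1,2}(D,\Y)$. Then $\Y$ is $\CAT(\kappa)$ if and only if every harmonic map from a three-dimensional domain to $\Y$ satisfies \eqref{eq:BES}.
\end{corollary}
\begin{proof}
Necessity is in Theorem \ref{thm:known}. For the converse, recall the lower semicontinuity, trace and compactness theorems \cite[Theorems 1.6.1, 1.12.2, 1.13]{KS93}. Since $\Y$ is proper, they show that the trace of any Sobolev map is also the trace of a harmonic map.

In the proof of $(iii)\Rightarrow(i)$ above, the hypothesis $(iii)$ is used only for two kinds of boundary data. In Proposition \ref{prop:hermite} they are traces of Lipschitz maps. In Lemma \ref{le:torus} they are traces of maps $(x,z)\mapsto w(x)$, where $w$ fills a Lipschitz loop. Both kinds are traces of Sobolev maps, so that proof applies.
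\end{proof}

\end{document}
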